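\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{treilideal}{Treil's ideal theorem}
\newtheorem*{sliceideal}{Ideal theorem of Xu, Yang and Yuan}

\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\rd}{\mathrm d}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}

\title[Sharp ideal theorems and corona estimates]
{Sharp ideal theorems and corona estimates for slice regular and holomorphic functions}
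\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all nondecreasing functions $h$ for which the bound
$|f|\le h(|f_1|+\dots+|f_n|)$, $n\ge2$, forces a bounded slice regular
function $f$ on the quaternionic unit ball into the right ideal generated by
$f_1,\dots,f_n$. The criterion is
$\int_0^1\sup_{s\le t}\left(h(s)/s^{3}\right)\rd t/t<\infty$.
In particular, $h(t)=t^p$ works exactly when $p>3$. This answers questions of
Xu, Yang and Yuan. With the exponent $2$ in place of $3$, the same criterion
settles the case of generators preserving a common slice, as well as the
classical problem of ideals in $H^\infty(\D)$: Treil's sufficient condition
is necessary. We also show that the known corona estimates,
$\delta^{-2}\log(1/\delta)$ in the disk, $\delta^{-3}\log(1/\delta)$ in the
quaternionic ball and $\delta^{-r-1}\log(1/\delta)$ for matrices with $r$
rows, have the optimal order as $\delta\to0$.
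\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Let $H^\infty(\D)$ be the algebra of bounded holomorphic functions on the
unit disk $\D$. By Carleson's corona theorem \cite{C}, functions
$f_1,\dots,f_n\in H^\infty(\D)$ generate the whole algebra as soon as
\[
 S=|f_1|+\dots+|f_n|
\]
is bounded away from zero. When $S$ is not bounded below, one asks how small
$f$ must be, compared with $S$, in order to lie in the ideal. Call
$h:[0,\infty)\to[0,\infty)$ a \emph{gauge} if it is nondecreasing and
$h(0)=0$. The \emph{problem of ideals} is to describe the gauges for which
\begin{equation}\label{e:dom}
 |f|\le h(S)
\end{equation}
always implies that $f$ belongs to the ideal generated by $f_1,\dots,f_n$.

Wolff proved that $|f|\le S$ places $f^3$ in the ideal
\cite[Chapter~VIII]{G}. After work of Lin, Cegrell, Pau and Trent, surveyed
in \cite{HW,Tr07}, the best sufficient condition was found by Treil
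\cite{Tr07}. For $p>0$, put
\[
 \omega_p(t)=\sup_{0<s\le t}\frac{h(s)}{s^p},\qquad
 \cD_p(h)=\int_0^1\frac{\omega_p(t)}t\,\rd t\in[0,\infty].
\]
Thus $\cD_p(h)<\infty$ means that $h(t)\le t^p\omega(t)$ on $(0,1]$ for some
bounded nondecreasing function $\omega$ satisfying the Dini condition.

\begin{treilideal}
If $\cD_2(h)<\infty$ and $f,f_1,\dots,f_n\in H^\infty(\D)$ satisfy
\eqref{e:dom}, then $f\in\sum_\ell f_\ell H^\infty(\D)$.
\end{treilideal}

In the other direction, Treil \cite{Tr02} showed that $h(t)=t^2$ fails, and
he remarked in \cite{Tr07} that the argument reaches the scale
$t^2/\log\log(1/t)$. These results do not decide gauges such as
$t^2/\log(1/t)$.

Now let $H^\infty(\B)$ be the algebra of bounded slice regular functions on
the quaternionic unit ball $\B$, with the slice product $\ast$, and write
\[
 \cI(f_1,\dots,f_n)=f_1\ast H^\infty(\B)+\dots+f_n\ast H^\infty(\B).
\]
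The corona theorem for this algebra is due to Colombo, Pozzi, Sabadini and
Wick \cite{CPSW}; see also \cite{CPSW2,LLZ}. Xu, Yang and Yuan \cite{XYY}
posed the problem of ideals in $H^\infty(\B)$ and proved the following result
\cite[Theorem~1.4]{XYY}.

\begin{sliceideal}
Let $f,f_1,\dots,f_n\in H^\infty(\B)$ satisfy \eqref{e:dom}. Then
$f\in\cI(f_1,\dots,f_n)$ if $\cD_4(h)<\infty$, and also if
$\cD_2(h)<\infty$ and the generators preserve a common slice.
\end{sliceideal}

They showed that $h(t)=t^2$ fails. They asked whether $h(t)=t^p$ suffices
for general generators when $2<p\le4$, and whether the Dini condition can be
weakened \cite[Remark~1.7]{XYY}. Our main theorem solves the problem of
ideals in both algebras. It assumes no regularity of the gauge.

\begin{thm}\label{t:main}
Let $h$ be a gauge and let $n\ge2$.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item The bound \eqref{e:dom} implies $f\in\cI(f_1,\dots,f_n)$ for all
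$f,f_1,\dots,f_n\in H^\infty(\B)$ if and only if $\cD_3(h)<\infty$.
If $\cD_3(h)=\infty$, there is a counterexample with $f$ intrinsic.
\item The same implication holds for all data whose generators preserve a
common slice if and only if $\cD_2(h)<\infty$. If $\cD_2(h)=\infty$, there is
a counterexample in which all the functions are intrinsic.
\item The bound \eqref{e:dom} implies $f\in\sum_\ell f_\ell H^\infty(\D)$ for
all $f,f_1,\dots,f_n\in H^\infty(\D)$ if and only if $\cD_2(h)<\infty$.
\end{enumerate}
\end{thm}

Sufficiency in (ii) and (iii) is contained in the two theorems quoted above.
The new assertions are both directions of (i) and necessity in (ii) and
(iii). Evaluating $\cD_3$ and $\cD_2$ gives the following consequence.

\begin{cor}\label{c:power}
Let $n\ge2$. For arbitrary generators in $H^\infty(\B)$, the gauge $t^p$
guarantees ideal membership if and only if $p>3$, and a gauge equal to
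$t^3[\log(1/t)]^{-\alpha}$ near zero does so if and only if $\alpha>1$.
In $H^\infty(\D)$, a gauge equal to $t^2[\log(1/t)]^{-\alpha}$ near zero
guarantees ideal membership if and only if $\alpha>1$.
\end{cor}

The exponents $2$ and $3$ are the cases $r=1$ and $r=2$ of a theorem on
matrices with $r$ rows. Vectors carry the Euclidean norm and matrices the
operator norm.

\begin{thm}\label{t:matrix}
Let $h$ be a gauge and let $m>r\ge1$. The following are equivalent.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item Whenever $M\in H^\infty(\D)^{r\times m}$ and
$H\in H^\infty(\D)^{r\times r}$ satisfy
\begin{equation}\label{e:rows}
 \|yH(z)\|\le h\left(\|yM(z)\|\right)
\end{equation}
for all $z\in\D$ and all unit rows $y$, the equation $MX=H$ has a solution
$X\in H^\infty(\D)^{m\times r}$.
\item $\cD_{r+1}(h)<\infty$.
\end{enumerate}
\end{thm}

The proof of necessity is quantitative, and it determines the growth of the
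corona constants. If $\delta^2\le\sum|f_\ell|^2\le1$ on $\D$, Uchiyama
\cite{U} solved the corona equation with norm
$O(\delta^{-2}\log(1/\delta))$. The best lower bound that we know of is
$c\,\delta^{-2}\log\log(1/\delta)$, due to Treil \cite{Tr02}. For matrices
with $r$ rows, the upper bound $C_r\delta^{-r-1}\log(1/\delta)$ is due to
Trent; see Treil and Wick \cite[Theorem~0.1]{TW}. Treil \cite{Tr04} gave the
lower bound $(3\delta/2)^{-r}$. In $H^\infty(\B)$, Lin, Lu and Zu
\cite[Theorem~1.1]{LLZ} obtained the upper bound
$O(\delta^{-3}\log(1/\delta))$. All three upper bounds have the right order
as $\delta\to0$.

\begin{thm}\label{t:corona}
Let $0<\delta\le2^{-8}$, and put $c_r=2^{-4r-7}/r$.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item For every $r\ge1$ there is $M\in H^\infty(\D)^{r\times(r+1)}$ with
$\delta^2I_r\le MM^*\le I_r$ on $\D$ such that every bounded holomorphic
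solution of $MX=I_r$ satisfies
\[
 \|X\|_\infty\ge c_r\,\delta^{-r-1}\log(1/\delta).
\]
\item There are $f_1,f_2\in H^\infty(\B)$ with
$\delta^2\le|f_1|^2+|f_2|^2\le1$ on $\B$ such that every solution of
$f_1\ast g_1+f_2\ast g_2=1$ in $H^\infty(\B)$ satisfies
\[
 \|g_1\|_\infty+\|g_2\|_\infty\ge c_2\,\delta^{-3}\log(1/\delta).
\]
\end{enumerate}
\end{thm}

We next return to Wolff's hypothesis $|f|\le S$. By
\cite[Theorem~1.1]{XYY}, it need not place any slice power of $f$ in the
ideal. Wolff's theorem does survive if $f$ alternates with its regular
conjugate $f^c$.

\begin{thm}\label{t:wolff}
Let $f,f_1,\dots,f_n\in H^\infty(\B)$ satisfy $|f|\le S$.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item The product $f\ast f^c\ast f\ast f^c\ast f$ belongs to
$\cI(f_1,\dots,f_n)$. For $n=2$, the product $f\ast f^c\ast f\ast f^c$ may
fail to belong to it.
\item If $f$ is intrinsic, then $f^{\ast4}\in\cI(f_1,\dots,f_n)$. For $n=2$
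and intrinsic $f$, the cube $f^{\ast3}$ may fail to belong to the ideal.
\end{enumerate}
\end{thm}

\begin{rem}
The supremum in the definition of $\omega_p$ cannot be omitted. Let
$t_k=\exp(-2^k)$, and let $h=2^{-k}t_k^p$ on $[t_k,t_{k-1})$ for $k\ge1$.
Then $\int_0^{t_0}h(t)t^{-p-1}\,\rd t<\infty$, whereas each of these
intervals contributes at least $1/2$ to $\cD_p(h)$.
\end{rem}

The lower bounds come from an argument of Bellman function type. If all
problems with gauge $h$ are solvable with a common bound, then Poletsky's
theorem on analytic disks produces a plurisubharmonic function on the space
of pairs $(M,X)$. By symmetry, this yields a convex function of the logarithm
of the size of $M$, and one explicit polynomial disk bounds its slope from
below. Convexity repeats that gain at all larger scales, which accounts for
the factor $\log(1/\delta)$.

For the upper bounds we follow Wolff's $\db$-method and adapt to matrices the
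scalar estimates of Treil \cite{Tr07} and of Hartz and Wick \cite{HW}. The
arguments in \cite{HT,XYY} require the right-hand side itself to be small in
terms of the maximal minors of $M$. We only require this of the pointwise
solution of least norm, and this saves one power of $t$ when $r=2$.

Section~\ref{s2} fixes notation and states the results that we quote.
Section~\ref{s3} proves Theorem~\ref{t:corona} and the negative parts of
Theorems~\ref{t:main}, \ref{t:matrix} and~\ref{t:wolff}. Their positive parts
are proved in Section~\ref{s4}.

\section{Preliminaries}\label{s2}

\subsection{Slice regular functions}
We refer to \cite{GSS} for the basic theory. A slice regular function on $\B$
is the sum of a convergent series $f(q)=\sum_{\nu\ge0}q^\nu a_\nu$ with
quaternionic coefficients. The slice product is the Cauchy product of such
series, and $f^c(q)=\sum_\nu q^\nu\bar a_\nu$. We call $f$ \emph{intrinsic}
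if every $a_\nu$ is real. Functions $f_1,\dots,f_n$ \emph{preserve a common
slice} if there is a quaternion $I$ with $I^2=-1$ such that each $f_\ell$
maps $\B\cap\C_I$ into $\C_I=\mathbb R+I\mathbb R$.

Given anticommuting imaginary units $I,J$, we identify $\C_I$ with $\C$. The
restriction of $f\in H^\infty(\B)$ to $\D$ splits as $F+GJ$, where
$F,G\in H^\infty(\D)$ and $|f|^2=|F|^2+|G|^2$.

\subsection{Complex matrix representations}
Put $\widehat F(z)=\overline{F(\bar z)}$ and
\[
 \chi(f)=\begin{pmatrix}F&G\\-\widehat G&\widehat F\end{pmatrix},\qquad
 J_0=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
To data $f,f_1,\dots,f_n\in H^\infty(\B)$ we attach the matrix functions
\begin{equation}\label{e:MH}
 H=\chi(f),\qquad M=[\,\chi(f_1)\ \cdots\ \chi(f_n)\,].
\end{equation}
The next lemma collects \cite[Proposition~3.1]{LLZ} and
\cite[Lemmas~2.4--2.6]{XYY}.

\begin{lem}\label{l:chi}
\textup{(i)} The map $\chi$ is an isometric isomorphism of real algebras from
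$H^\infty(\B)$ onto the set of $X\in H^\infty(\D)^{2\times2}$ with
$X(\bar z)=J_0\overline{X(z)}J_0^{-1}$. Intrinsic functions correspond to the
matrices $\lambda I_2$ with $\widehat\lambda=\lambda$.

\textup{(ii)} Let $z\in\D$, let $y=(y_1,y_2)$ be a unit row, and put
$q=(y_1+y_2J)^{-1}z(y_1+y_2J)$. Then
\[
 \|yH(z)\|=|f(q)|,\qquad \|yM(z)\|^2=\sum_{\ell=1}^n|f_\ell(q)|^2.
\]
Every $q\in\B$ arises in this way.

\textup{(iii)} We have $f\in\cI(f_1,\dots,f_n)$ if and only if $MX=H$ has a
bounded holomorphic solution.

\textup{(iv)} If the generators preserve $\C_I$, then
$f\in\cI(f_1,\dots,f_n)$ if and only if $F$ and $G$ lie in the ideal of
$H^\infty(\D)$ generated by the restrictions of $f_1,\dots,f_n$.
\end{lem}

Comparing Taylor coefficients shows that $\chi(f^c)$ is the adjugate of
$\chi(f)$. Hence
\begin{equation}\label{e:det}
 \chi(f\ast f^c)=(\det\chi(f))\,I_2.
\end{equation}

For $M\in\C^{r\times m}$, let $\sigma(M)$ be the minimum of $\|yM\|$ over
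unit rows $y$. Put $D=(\det MM^*)^{1/2}$, so that $\sigma(M)^r\le D$. When
$D>0$, we write $M^\dagger=M^*(MM^*)^{-1}$; then $M^\dagger\tau$ is the
solution of $MX=\tau$ of least norm. The standard basis columns are denoted
by $e_1,e_2,\dots$.

For $t\ge t_0$ we have
$\omega_p(t)\le\max\{\omega_p(t_0),h(t)t_0^{-p}\}$. It follows that the
finiteness of $\cD_p(h)$ depends only on the values of $h$ near zero. It is
also unchanged when $h(t)$ is replaced by $h(Lt)$ with $L>0$.

\subsection{Analytic disks and approximation}
An \emph{analytic disk} in an open set $\Omega\subset\C^N$ is a map $\gamma$
that is holomorphic near $\overline\D$ and satisfies
$\gamma(\overline\D)\subset\Omega$. The symbol $\int_\T$ denotes the mean
value over the unit circle. We use two classical theorems. For the first, see
\cite{Pol,BS} or \cite[Theorem~1.1]{DF}; it requires no pseudoconvexity.

\begin{thm}[Poletsky]\label{t:pol}
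Let $\varphi$ be a real continuous function on an open set
$\Omega\subset\C^N$. On each component of $\Omega$, the envelope
\[
 \Psi(p)=\inf\Big\{\int_\T\varphi\circ\gamma:\
 \gamma\text{ is an analytic disk in }\Omega,\ \gamma(0)=p\Big\}
\]
is plurisubharmonic or identically $-\infty$.
\end{thm}

\begin{thm}[Nersesyan {\cite{Ner}}; see {\cite[Chapter~IV, \S3]{Gai}}]
\label{t:ner}
Let $E\subsetneq\C$ be closed, and suppose that its complement in the Riemann
sphere is connected and is locally connected at $\infty$. Suppose also that,
for every compact set $K$, the components of the interior of $E$ that meet
$K$ have bounded union. Let $F$ be continuous on $E$ and holomorphic in its
interior, and let $\varepsilon$ be positive and continuous on $E$. Then there
is an entire function $G$ with $|G-F|<\varepsilon$ on $E$.
\end{thm}

\section{Counterexamples}\label{s3}

For a gauge $h$, put $h_-(t)=\sup_{s<t}h(s)$ and $h_-(0)=0$. This function is
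lower semicontinuous, so the set
\[
 \Omega_{r,m}(h)=\left\{(M,\lambda)\in\C^{r\times m}\times\C:\
 \|M\|<1,\ |\lambda|<h_-(\sigma(M))\right\}
\]
is open and bounded. We first estimate solutions along analytic disks in this
set. We then combine all such disks into a single symmetric one.

\subsection{A lower bound for the solutions}

\begin{prop}\label{p:lower}
Let $m>r\ge1$ and $A>0$. Suppose that, for every analytic disk $(M,\lambda)$
in $\Omega_{r,m}(h)$, the equation $MX=\lambda I_r$ has a holomorphic
solution on $\D$ with $\|X\|_\infty\le A$. Then
\begin{equation}\label{e:lower}
 \int_0^{1/16}\frac{\omega_{r+1}(t)}t\,\rd t\le2^{4r+6}rA.
\end{equation}
\end{prop}

\begin{proof}
In this proof $M$ has size $r\times(r+1)$. We use the hypothesis in the
following form.
\begin{itemize}
\item[(H)] If $M$ and a column $\tau$ are holomorphic near $\overline\D$, with
$\|M\|<1$ and $\|\tau\|<h_-(\sigma(M))$ on $\overline\D$, then $MY=\tau$ has
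a holomorphic solution with $\|Y\|_\infty\le rA$.
\end{itemize}
To obtain (H), append zero columns to $M$, solve
$[M\ 0]X_\ell=\tau_\ell I_r$ for each entry $\tau_\ell$ of $\tau$, and keep
the first $r+1$ entries of $\sum_\ell X_\ell e_\ell$.

\smallskip
\noindent\emph{Step 1. The envelope and its symmetries.}
Define the column $w(M)\in\C^{r+1}$ by requiring that
\[
 y\,w(M)=\det\begin{pmatrix}M\\y\end{pmatrix}
\]
for every row $y$. Its entries are the signed maximal minors of $M$. Thus $w$
is a polynomial map, $\|w(M)\|=(\det MM^*)^{1/2}$, and $w(M)$ spans $\ker M$
when $\sigma(M)>0$. On the open set
\[
 \cO=\left\{(M,X)\in\C^{r\times(r+1)}\times\C^{r+1}:\
 \|M\|<1,\ \|MX\|<h_-(\sigma(M))\right\}
\]
we have $\sigma(M)>0$, and we define
\[
 u(M,X)=\frac{w(M)^*X}{\|w(M)\|^2},\qquad
 \varphi(M,X)=\frac{2rA}{\|w(M)\|}-\re u(M,X).
\]
Let $\Psi$ be the envelope of $\varphi$ from Theorem~\ref{t:pol}, and put
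$B=\Psi+\re u$. Constant disks give $\Psi\le\varphi$, that is,
\begin{equation}\label{e:Bupper}
 B(M,X)\le\frac{2rA}{\|w(M)\|}.
\end{equation}
By Theorem~\ref{t:pol}, every analytic disk $\gamma$ in $\cO$ with
$u(\gamma(0))=0$ satisfies
\begin{equation}\label{e:submean}
 B(\gamma(0))+\int_\T\re u\circ\gamma\le\int_\T B\circ\gamma.
\end{equation}

Let $U,V$ be unitary matrices of orders $r$ and $r+1$ with $\det U=\det V$,
and let $\zeta\in\C$. The definition of $w$ gives $w(UMV^*)=Vw(M)$. Hence
\[
 (M,X)\longmapsto\left(UMV^*,\,V(X+\zeta w(M))\right)
\]
is a holomorphic automorphism of $\cO$ that preserves $\|w\|$ and adds
$\zeta$ to $u$. It subtracts $\re\zeta$ from $\varphi$, and therefore from
$\Psi$. So it leaves $B$ invariant.

Suppose that $(M,X)\in\cO$ satisfies
\begin{equation}\label{e:normal}
 MM^*=\diag(a_1^2,\dots,a_r^2),\qquad MX=\theta e_1,
\end{equation}
with $a_\ell>0$ and $\theta\in\C$. Choose a diagonal unitary $U$ with
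$U\theta e_1=|\theta|e_1$. Let the first $r$ rows of $V$ be the normalized
rows of $UM$, and choose its last row so that $V$ is unitary and
$\det V=\det U$. For a suitable $\zeta$, the automorphism sends $(M,X)$ to
\[
 \left([\,\diag(a_1,\dots,a_r)\ \ 0\,],\ |\theta|a_1^{-1}e_1\right).
\]
Therefore, at points satisfying \eqref{e:normal}, we may write
$B(M,X)=b(a_1,\dots,a_r;|\theta|)$. Put
\[
 \beta(a,\theta)=b(a,\dots,a;\theta),\qquad 0<a<1,\quad0\le\theta<h_-(a).
\]

\smallskip
\noindent\emph{Step 2. The inequality $\beta(a,0)\ge0$.}
Let $(M,X)$ be an analytic disk in $\cO$ with $X(0)=0$. We must show that
$\int_\T\varphi(M,X)\ge0$. Put $\tau=MX$, so that $\tau(0)=0$, and for an
integer $N\ge1$ consider
\[
 M_N(z)=M(z^N),\qquad \tau_N(z)=\frac{\tau(z^N)}{2z}.
\]
For $1/2\le|z|\le1$ we have
$\|\tau_N(z)\|\le\|\tau(z^N)\|<h_-(\sigma(M_N(z)))$. For $|z|\le1/2$,
Schwarz's lemma gives $\|\tau_N(z)\|\le2^{-N}\|\tau\|_\infty$. The function
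$h_-(\sigma(M))$ is positive and lower semicontinuous on $\overline\D$, so it
has a positive minimum. Thus (H) applies to $(M_N,\tau_N)$ when $N$ is large.

Let $Y$ be the resulting solution. The function $2zY(z)-X(z^N)$ takes its
values in $\ker M_N(z)$ and vanishes at the origin. Since $w(M_N)$ has no
zeros on $\overline\D$,
\[
 2zY(z)=X(z^N)+g(z)\,w(M_N(z)),\qquad g\in H^\infty(\D),\quad g(0)=0.
\]
Hence $u(M_N,2zY)=u(M(z^N),X(z^N))+g$. The mean of $g$ is zero, and
$z\mapsto z^N$ preserves means. Consequently,
\[
 \int_\T\re u(M,X)=\int_\T\re u(M_N,2zY)
 \le\int_\T\frac{2rA}{\|w(M_N)\|}=\int_\T\frac{2rA}{\|w(M)\|},
\]
as required.

\smallskip
\noindent\emph{Step 3. Monotonicity and convexity.}
For complex $a,\theta$ with $0<|a|<1$ and $|\theta|<h_-(|a|)$, the point
$([\,aI_r\ \ 0\,],\theta a^{-1}e_1)$ lies in $\cO$ and depends
holomorphically on $(a,\theta)$. At this point $u=0$, so
$\Psi=\beta(|a|,|\theta|)$.

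A radial subharmonic function on a disk is nondecreasing in the radius. Hence
$\beta(a,\theta)$ is nondecreasing in $\theta$, and Step~2 and
\eqref{e:Bupper} give
\begin{equation}\label{e:betabounds}
 0\le\beta(a,\theta)\le2rA\,a^{-r}.
\end{equation}
A radial subharmonic function on an annulus is convex in the logarithm of the
radius. Hence, for fixed $\theta$, the function $\beta(a,\theta)$ is convex
in $\log a$ on the interval $\{a<1:h_-(a)>\theta\}$.

\smallskip
\noindent\emph{Step 4. The gain at one scale.}
We claim that, if $0<a<1/2$ and $0\le\theta<h(a/4)$, then
\begin{equation}\label{e:gain}
 \beta(2a,\theta)\ge\beta(a,\theta)+\frac{\theta}{2a^{r+1}}.
\end{equation}
Consider the polynomials
\[
 F_1=1+z,\qquad F_2=z-z^2,\qquad G_1=1-z+\frac{z^2}2,\qquad G_2=\frac z2.
\]
They satisfy $F_1G_1+F_2G_2=1$, and $|F_1|^2+|F_2|^2=4$ on $\T$. Since
$|G_1|+|G_2|\le3$ on $\overline\D$, we have
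$1/9\le|F_1|^2+|F_2|^2\le4$ there. Moreover,
\begin{equation}\label{e:mean}
 \int_\T\left(\overline{F_1}G_2-\overline{F_2}G_1\right)=\frac12+\frac32=2.
\end{equation}
Let $M(z)$ have first row $a(F_1e_1+F_2e_{r+1})^{\mathsf T}$ and $\ell$th row
$ae_\ell^{\mathsf T}$ for $2\le\ell\le r$. Put
$X=\theta a^{-1}(G_1e_1+G_2e_{r+1})$. The rows of $M$ are orthogonal,
$a/3\le\sigma(M)\le\|M\|\le2a$, and $MX=\theta e_1$. So $(M,X)$ is an analytic
disk in $\cO$. Along it,
\[
 w(M)=a^r(F_1e_{r+1}-F_2e_1),\qquad
 u(M,X)=\frac{\theta}{a^{r+1}}\cdot
 \frac{\overline{F_1}G_2-\overline{F_2}G_1}{|F_1|^2+|F_2|^2}.
\]
In particular, $u=0$ at $z=0$. By \eqref{e:submean} and \eqref{e:mean},
\[
 \beta(a,\theta)+\frac{\theta}{2a^{r+1}}\le b(2a,a,\dots,a;\theta).
\]
This is \eqref{e:gain} when $r=1$.

For $2\le\ell\le r$, put $a_1=\dots=a_{\ell-1}=2a$ and
$a_\ell=\dots=a_r=a$, and consider the analytic disk in $\cO$ given by
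\[
 M(z)=[\,\diag(a_1,\dots,a_r)\ \ \sqrt3\,az\,e_\ell\,],\qquad
 X(z)=\frac{\theta}{2a}\,e_1.
\]
Here $\ker M$ lies in the span of $e_\ell$ and $e_{r+1}$, so $u=0$ along the
disk. The rows of $M$ are orthogonal, and the $\ell$th row has length $2a$ on
$\T$. By \eqref{e:submean}, replacing $a_\ell=a$ by $2a$ does not decrease
$b$. Doing so for $\ell=2,\dots,r$ proves \eqref{e:gain}.

\smallskip
\noindent\emph{Step 5. Summation over scales.}
For $k\ge1$, put
\[
 d_k=2^{k(r+1)}h(2^{-k-2}),\qquad \theta_k=\tfrac12h(2^{-k-2}).
\]
Fix $N\ge2$ with $d_N>0$. Then $\beta_k=\beta(2^{-k},\theta_k)$ is defined
for $1\le k\le N$. For $2\le k\le N$, inequality \eqref{e:gain} says that
$\beta(\cdot,\theta_k)$ increases by at least $d_k/4$ between $2^{-k}$ and
$2^{-k+1}$. By convexity, it increases by at least as much at every later
doubling of $a$. Since $\theta_l\ge\theta_k$ for $l<k$, we obtain
\begin{equation}\label{e:chain}
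 \beta_l\ge\beta(2^{-l},\theta_k)\ge\beta_k+\tfrac14(k-l)d_k,
 \qquad1\le l<k\le N.
\end{equation}

Let $N=k_0>k_1>\dots>k_P\ge2$ be the indices $k\in[2,N]$ for which
$d_k=\max\{d_k,\dots,d_N\}$, and put $k_{P+1}=1$. If
$k_{\nu+1}<l\le k_\nu$, then $\max\{d_l,\dots,d_N\}=d_{k_\nu}$. By
\eqref{e:chain} and \eqref{e:betabounds},
\[
 \sum_{l=2}^N\max_{l\le k\le N}d_k
 =\sum_{\nu=0}^P(k_\nu-k_{\nu+1})d_{k_\nu}
 \le4(\beta_1-\beta_N)\le2^{r+3}rA.
\]
This holds for every $N\ge2$ with $d_N>0$, so
$\sum_{l\ge2}\sup_{k\ge l}d_k\le2^{r+3}rA$. Finally,
$h(s)s^{-r-1}\le8^{r+1}d_k$ for $2^{-k-3}<s\le2^{-k-2}$. Therefore
\[
 \omega_{r+1}(t)\le8^{r+1}\sup_{k\ge l}d_k,\qquad2^{-l-3}<t\le2^{-l-2}.
\]
Integrating against $\rd t/t$ and summing over $l\ge2$ gives \eqref{e:lower}.
\end{proof}

\begin{cor}\label{c:inverse}
Let $m>r\ge1$ and $0<\delta\le2^{-8}$. Suppose that every analytic disk in
$\{M\in\C^{r\times m}:\sigma(M)>\delta,\ \|M\|<1\}$ has a holomorphic right
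inverse of norm at most $A$. Then $A\ge c_r\delta^{-r-1}\log(1/\delta)$.
\end{cor}

\begin{proof}
Let $h_\delta$ be the indicator function of $[\delta,\infty)$. The set
$\Omega_{r,m}(h_\delta)$ is the product of the given set with $\D$, so
Proposition~\ref{p:lower} applies. The integral in \eqref{e:lower} equals
$\delta^{-r-1}\log(1/(16\delta))$, which is at least
$\frac12\delta^{-r-1}\log(1/\delta)$.
\end{proof}

\subsection{A universal symmetric disk}

The next lemma passes from unbounded constants to a single counterexample,
and at the same time imposes the symmetry needed for slice regular functions.
It is a variant of Birkhoff's construction of universal functions; compare
the dense holomorphic disks of \cite{FW}.

\begin{lem}\label{l:universal}
Let $\mathcal V$ be a finite-dimensional complex normed space with a
conjugate-linear isometric involution $\mathfrak s$. Let
$\Omega\subset\mathcal V$ be a bounded connected open set that is invariant
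under $\mathfrak s$ and contains a fixed point of $\mathfrak s$. Then there
is a holomorphic map $\Gamma:\D\to\Omega$ with
$\Gamma(\bar z)=\mathfrak s\,\Gamma(z)$ and with the following property.

If $P,Q$ are matrix-valued polynomials on $\mathcal V$ and
$P(\Gamma)X=Q(\Gamma)$ has a holomorphic solution of norm at most $A$, then
so does $P(\gamma)X=Q(\gamma)$ for every analytic disk $\gamma$ in $\Omega$.
\end{lem}

\begin{proof}
Choose a countable family of analytic disks in $\Omega$ that is uniformly
dense among all of them. List it as $\gamma_1,\gamma_2,\dots$, with each
member repeated infinitely often. The set
\[
 E=i\mathbb R\cup\bigcup_{k\in\mathbb Z\setminus\{0\}}
 \left(3ki+\overline\D\right)
\]
satisfies the hypotheses of Theorem~\ref{t:ner}. Indeed, each point outside
$E$ is joined to $\infty$ by a horizontal ray that avoids $E$ and along which
the modulus increases, and a compact set meets only finitely many of the
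disks.

Define a continuous map $F:E\to\Omega$ as follows. Let $F(0)$ be a fixed
point of $\mathfrak s$, and put $F(3ki+z)=\gamma_k(z)$ for $k\ge1$ and
$|z|\le1$. On the remaining segments of the positive imaginary axis, use
paths in $\Omega$. Extend to the lower half-plane by
$F(\bar\zeta)=\mathfrak sF(\zeta)$.

Choose a positive continuous function $\varepsilon$ on $E$ such that
$\varepsilon(\bar\zeta)=\varepsilon(\zeta)$,
$\varepsilon<\operatorname{dist}(F,\mathcal V\setminus\Omega)$, and
$\varepsilon\le1/k$ on $3ki+\overline\D$ for $k\ge1$. Theorem~\ref{t:ner},
applied to each coordinate, gives an entire map $G$ with
$\|G-F\|<\varepsilon$ on $E$. Replacing $G(\zeta)$ by
$\frac12(G(\zeta)+\mathfrak sG(\bar\zeta))$ preserves this inequality and
makes $G(\bar\zeta)=\mathfrak sG(\zeta)$.

The set $G^{-1}(\Omega)$ is an open neighborhood of $E$. Write
$E=\{x+iy:|x|\le e(y)\}$, where $e$ is even and continuous. For a
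sufficiently small positive, even, continuous function $e_0$, the simply
connected domain
\[
 W=\{x+iy:|x|<e(y)+e_0(y)\}
\]
lies in $G^{-1}(\Omega)$. The Riemann map $R:\D\to W$ with $R(0)=0$ and
$R'(0)>0$ commutes with conjugation. Put $\Gamma=G\circ R$ and
$\phi_k(z)=R^{-1}(3ki+z)$. Then $\Gamma$ has the required symmetry, and
$\|\Gamma\circ\phi_k-\gamma_k\|_\infty\le1/k$.

Every analytic disk $\gamma$ in $\Omega$ is thus the uniform limit of a
subsequence of $\Gamma\circ\phi_k$. If $P(\Gamma)X=Q(\Gamma)$ and
$\|X\|_\infty\le A$, then by Montel's theorem a further subsequence of
$X\circ\phi_k$ converges to the desired solution for $\gamma$.
\end{proof}

We call $\Gamma$ a \emph{universal disk} for $\Omega$. If $\Omega_{r,m}(h)$
is nonempty, it is connected and contains the points
$([\,aI_r\ \ 0\,],0)$ with $a<1$ close to $1$. To reach such a point from
$(M,\lambda)$, shrink $\lambda$ to zero, increase all the singular values of
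$M$ to $a$, and deform the unitary factors of a singular value decomposition
to the identity.

Lemma~\ref{l:universal} therefore applies to $\Omega_{r,m}(h)$ with
$\mathfrak s$ equal to entrywise conjugation. For $r=2$ and $m=4$, it also
applies with the \emph{quaternionic involution}, which conjugates scalars and
sends each $2\times2$ block $Y$ to $J_0\overline YJ_0^{-1}$. This involution
preserves the singular values of $M$. By Lemma~\ref{l:chi}, the corresponding
universal disk $(M,\lambda)$ has the form
\begin{equation}\label{e:quatdisk}
 M=[\,\chi(f_1)\ \ \chi(f_2)\,],\qquad\lambda I_2=\chi(f),
\end{equation}
where $f,f_1,f_2\in H^\infty(\B)$ and $f$ is intrinsic. Since
$|\lambda|\le h(\sigma(M))\le h(\|yM\|)$ for every unit row $y$, we have
\begin{equation}\label{e:quatbound}
 |f|\le h\left((|f_1|^2+|f_2|^2)^{1/2}\right)\le h(|f_1|+|f_2|)
 \quad\text{on }\B.
\end{equation}

\subsection{Proof of the negative statements}

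\begin{proof}[Proof of necessity in Theorems~\ref{t:main} and~\ref{t:matrix}]
Suppose that $\cD_{r+1}(h)=\infty$. Then $h>0$ on $(0,\infty)$, so
$\Omega_{r,m}(h)$ is nonempty. Let $(M,\lambda)$ be a universal disk for it.
The matrices $M$ and $H=\lambda I_r$ satisfy \eqref{e:rows}. If $MX=H$ had a
bounded holomorphic solution, Lemma~\ref{l:universal} and
Proposition~\ref{p:lower} would give $\cD_{r+1}(h)<\infty$. This proves that
(i) implies (ii) in Theorem~\ref{t:matrix}.

For Theorem~\ref{t:main} it is enough to treat $n=2$, since zero generators
can be added. Take $r=2$, $m=4$ and the quaternionic involution. By
\eqref{e:quatdisk}, \eqref{e:quatbound} and Lemma~\ref{l:chi}(iii), we obtain
the counterexample in part (i).

Now take $r=1$, $m=2$ and complex conjugation. We obtain a counterexample for
part (iii) whose three functions satisfy $\widehat F=F$. They extend to
intrinsic functions on $\B$. These satisfy \eqref{e:dom} by
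Lemma~\ref{l:chi}(ii), and they give the counterexample in part (ii) by
Lemma~\ref{l:chi}(iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:corona}]
Let $(M,\lambda)$ be a universal disk for $\Omega_{r,m}(h_\delta)$, where
$h_\delta$ is the indicator function of $[\delta,\infty)$. Then
$\delta^2I_r\le MM^*\le I_r$. By Lemma~\ref{l:universal} and
Corollary~\ref{c:inverse}, every bounded holomorphic right inverse of $M$ has
norm at least $c_r\delta^{-r-1}\log(1/\delta)$. The case $m=r+1$ is (i).

For (ii), take $r=2$, $m=4$ and $f_1,f_2$ as in \eqref{e:quatdisk}. The
pointwise bounds follow from Lemma~\ref{l:chi}(ii). Stacking $\chi(g_1)$ and
$\chi(g_2)$ gives a right inverse of $M$ of norm at most
$\|g_1\|_\infty+\|g_2\|_\infty$.
\end{proof}

\begin{proof}[Proof of the negative parts of Theorem~\ref{t:wolff}]
For (ii), take $f,f_1,f_2$ from \eqref{e:quatdisk} with $h(t)=t$. Then $f$ is
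intrinsic and $|f|\le S$. Suppose that $f^{\ast3}\in\cI(f_1,f_2)$. By
Lemma~\ref{l:universal}, there is $A$ such that $MX=\lambda^3I_2$ has a
solution of norm at most $A$ for every analytic disk $(M,\lambda)$ in
$\Omega_{2,4}(h)$. Taking $\lambda\equiv\delta$, we see that every analytic
disk $M$ with $\sigma(M)>\delta$ and $\|M\|<1$ has a right inverse of norm at
most $A\delta^{-3}$. For small $\delta$, this contradicts
Corollary~\ref{c:inverse}.

For (i), apply Lemma~\ref{l:universal}, with the quaternionic involution, to
\[
 \Omega=\left\{(M,H)\in\C^{2\times4}\times\C^{2\times2}:\
 HH^*<MM^*<I_2\right\}.
\]
This set is invariant, and it is connected by the same deformation as before.
By Lemma~\ref{l:chi}, the universal disk has the form \eqref{e:MH} with
$|f|^2\le|f_1|^2+|f_2|^2$. Suppose that
$f\ast f^c\ast f\ast f^c\in\cI(f_1,f_2)$. By \eqref{e:det}, there is $A$ such
that $MX=(\det H)^2I_2$ has a solution of norm at most $A$ for every analytic
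disk in $\Omega$. Apply this to
\[
 M=\begin{pmatrix}F_1&F_2&0&0\\0&0&1/2&0\end{pmatrix},\qquad
 H=\begin{pmatrix}\delta&0\\0&1/4\end{pmatrix},
\]
where $(F_1,F_2)$ is any analytic disk with $\delta^2<|F_1|^2+|F_2|^2<1$. The
upper left entry gives $F_1X_{11}+F_2X_{21}=\delta^2/16$. So $(F_1,F_2)$ has
a right inverse of norm at most $16A\delta^{-2}$, which again contradicts
Corollary~\ref{c:inverse} for small $\delta$.
\end{proof}

\section{Sufficient conditions}\label{s4}

Write $\Delta=\partial\db$ and
$\rd\nu=\frac2\pi\log\frac1{|z|}\,\rd x\,\rd y$. With this normalization,
Green's formula reads $\int_\T g-g(0)=\int_\D\Delta g\,\rd\nu$.

\subsection{An estimate for the $\db$-equation}

The following lemma is Wolff's $\db$-estimate \cite[Chapter~VIII]{G},
combined with Uchiyama's embedding lemma. We include the standard proof
because we need it for vector-valued functions.

\begin{lem}\label{l:dbar}
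Let $G$ be smooth near $\overline\D$, with values in a finite-dimensional
Hilbert space $\mathcal E$, and let $K>0$. Let $\rho:\D\to[0,K]$ be
continuous. Suppose that, outside a finite set, $\rho$ is $C^2$ and
\[
 \|G\|^2\le K\Delta\rho,\qquad\|\partial G\|\le\Delta\rho.
\]
Then $\db U=G$ has a bounded smooth solution on $\D$ whose radial limits
satisfy $\|U\|\le7K$ almost everywhere on $\T$.
\end{lem}

\begin{proof}
Finite sets are removable for continuous subharmonic functions, so $\rho$ is
subharmonic. For smooth subharmonic $\rho\ge0$ and holomorphic $g$, one has
$\Delta(e^{\rho/K}|g|^2)\ge K^{-1}|g|^2\Delta\rho$. Green's formula, together
with dilation, mollification and Fatou's lemma, therefore gives
\[
 \int_\D|g|^2\Delta\rho\,\rd\nu\le eK\int_\T|g|^2,\qquad g\in H^2(\D).
\]
Let $k$ be a polynomial with values in the dual of $\mathcal E$, with
$k(0)=0$ and $\int_\T\|k\|=1$. The outer function $g$ with $|g|^2=\|k\|$ on
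$\T$ satisfies $\|k\|\le|g|^2$ on $\D$. Also, $\|k\|$ is subharmonic, and
$\Delta\|k\|\ge\|k'\|^2/(4\|k\|)$ away from the zeros of $k$. Hence
\[
 \int_\D\|k\|\Delta\rho\,\rd\nu\le eK,\qquad
 \int_\D\frac{\|k'\|^2}{\|k\|}\,\rd\nu\le4.
\]
Let $U_0$ be a smooth solution of $\db U_0=G$ near $\overline\D$. Green's
formula and the Cauchy--Schwarz inequality give
\[
 \Big|\int_\T kU_0\Big|=\Big|\int_\D(k'G+k\,\partial G)\,\rd\nu\Big|
 \le2\sqrt e\,K+eK\le7K.
\]
By the Hahn--Banach theorem, there is a bounded holomorphic $\mathcal
E$-valued function $U_1$ with $\|U_0-U_1\|\le7K$ almost everywhere on $\T$.
Take $U=U_0-U_1$.
\end{proof}

\subsection{A matrix ideal theorem}

For $r=1$, the next proposition is Treil's ideal theorem. Its proof uses a
convex function of $\log D$, as in \cite{Tr07,TW}, and the Laplacian of the
quotient $s$ below, whose scalar version is the key estimate of \cite{HW}.
Exterior products are a standard tool in the matrix corona problem; see
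\cite{And,HT}.

\begin{prop}\label{p:upper}
Let $\eta:(0,1]\to[0,\infty)$ be nondecreasing, with
\[
 N(\eta)=\eta(1)+\int_0^1\frac{\eta(t)}t\,\rd t<\infty.
\]
Let $M\in H^\infty(\D)^{r\times m}$ satisfy $\|M\|_\infty\le1$ and
$D=(\det MM^*)^{1/2}\not\equiv0$. If $\tau\in H^\infty(\D)^r$ and
\begin{equation}\label{e:least}
 \|M^\dagger\tau\|\le D\,\eta(D)\qquad\text{wherever }D>0,
\end{equation}
then $MX=\tau$ has a holomorphic solution with $\|X\|_\infty\le CN(\eta)$,
where $C$ is an absolute constant.
\end{prop}

\begin{proof}
\emph{Step 1. Reductions.}
We may assume that $\tau\not\equiv0$. Averaging $\eta(\min\{1,xt\})$ against
a smooth probability density compactly supported in $1<x<2$ gives a smooth
nondecreasing majorant of $\eta$ and at most doubles $N(\eta)$. So we assume
that $\eta$ is smooth. The zeros of $D$ are the common zeros of the maximal
minors, and hence are isolated. By dilation and Montel's theorem, we may
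assume that $M$ and $\tau$ are holomorphic near $\overline\D$ and that $D>0$
on $\T$.

Suppose that $D(z_0)=0$. After multiplying $M$ and $\tau$ on the left by a
constant unitary matrix, we may assume that the first row of $M$ vanishes at
$z_0$. Since $\tau=M(M^\dagger\tau)$ and $M^\dagger\tau$ is bounded, the
first entry of $\tau$ also vanishes there. Divide this row and this entry by
the Blaschke factor at $z_0$. This changes neither the solutions of $MX=\tau$
nor $M^\dagger\tau$, and it does not decrease $D$. It preserves
$\|M\|_\infty\le1$ by the maximum principle, and it lowers the order of the
common zero of the minors. After finitely many such steps we have $D>0$ on
$\overline\D$, and \eqref{e:least} holds there by continuity.

\smallskip
\noindent\emph{Step 2. The $\db$-equation.}
Put $X_0=M^\dagger\tau$. Since $M^*$ is antiholomorphic and $MX_0=\tau$,
\begin{equation}\label{e:ranges}
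 X_0,\ \partial X_0\in\ran M^*,\qquad\db X_0\in\ker M=(\ran M^*)^\perp.
\end{equation}
Let $\mu\in\bigwedge^r\C^m$ be the exterior product of the columns of $M^*$.
It is antiholomorphic, and $\|\mu\|=D$. Define
$T(z):\C^m\to\bigwedge^{r+1}\C^m$ by $Tx=\mu\wedge x$. Then $TM^*=0$ and
$T^*T=D^2\Pi$, where $\Pi$ is the orthogonal projection onto $\ker M$. Thus
$T^*$ is holomorphic, $MT^*=0$ and $\|T^*\|\le1$. Put
\[
 G=D^{-2}\mu\wedge\db X_0.
\]
By \eqref{e:ranges}, we have $T^*G=\db X_0$ and $\|\db X_0\|=D\|G\|$. If
$\db U=G$, then
\begin{equation}\label{e:solution}
 X=X_0-T^*U
\end{equation}
is a holomorphic solution of $MX=\tau$.

To estimate $G$, put
\[
 v=\log D^2,\qquad\kappa=(\Delta v)^{1/2},\qquad
 s=\frac{\|X_0\|}D,\qquad Z=\partial X_0-(\partial v)X_0.
\]
Since $v=\log\|\mu\|^2$, the component of $\db\mu$ orthogonal to $\mu$ has
norm $D\kappa$. For $x\in\ran M^*$ we have $\mu\wedge x=0$, and therefore
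$\|\db\mu\wedge x\|\le D\kappa\|x\|$. Differentiating $\mu\wedge X_0=0$, and
then using $\partial\db\mu=0$, gives
\[
 G=-D^{-2}\,\db\mu\wedge X_0,\qquad\partial G=-D^{-2}\,\db\mu\wedge Z.
\]
Both $X_0$ and $Z$ lie in $\ran M^*$. Outside the finite zero set of $\tau$,
we conclude that
\begin{equation}\label{e:G}
 \|G\|\le\kappa s,\qquad\|\db X_0\|\le\kappa\|X_0\|,\qquad
 \|\partial G\|\le\kappa s\frac{\|Z\|}{\|X_0\|}.
\end{equation}

\smallskip
\noindent\emph{Step 3. A bounded subharmonic function.}
We continue to work outside the zeros of $\tau$. By \eqref{e:ranges},
$\langle\db X_0,X_0\rangle=0$. Applying $\partial$ gives
$\langle\Delta X_0,X_0\rangle=-\|\db X_0\|^2$. Hence
\[
 \partial\|X_0\|^2=\langle\partial X_0,X_0\rangle,\qquad
 \Delta\|X_0\|^2=\|\partial X_0\|^2-\|\db X_0\|^2.
\]
Write $Z=Z_1+Z_2$, with $Z_1$ parallel and $Z_2$ orthogonal to $X_0$. Then
$Z_2$ is also the component of $\partial X_0$ orthogonal to $X_0$. Since
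$2\log s=\log\|X_0\|^2-v$, the last identities and \eqref{e:G} yield
\[
 |\partial\log s|=\frac{\|Z_1\|}{2\|X_0\|},\qquad
 \Delta\log s=\frac{\|Z_2\|^2-\|\db X_0\|^2}{2\|X_0\|^2}-\frac{\kappa^2}2
 \ge\frac{\|Z_2\|^2}{2\|X_0\|^2}-\kappa^2.
\]
Now $\Delta s=s(|\partial\log s|^2+\Delta\log s)$, so
\begin{equation}\label{e:Deltas}
 \Delta s+2s\kappa^2\ge s\left(\frac{\|Z\|^2}{4\|X_0\|^2}+\kappa^2\right)
 \ge\kappa s\frac{\|Z\|}{\|X_0\|}\ge\|\partial G\|.
\end{equation}

For $x\le0$, put $\Phi(x)=\int_{-\infty}^x\eta(e^{t/2})\,\rd t$. This function
is convex, and $0\le\Phi\le2\int_0^1\eta(t)\,\rd t/t$. By \eqref{e:least},
$s\le\eta(D)=\Phi'(v)$, and thus $\Delta\Phi(v)\ge s\kappa^2$. Put
$\rho=s+3\Phi(v)$ and $K=6N(\eta)$. Then $\rho$ is continuous and
$0\le\rho\le K$. By \eqref{e:Deltas} and \eqref{e:G},
\[
 \Delta\rho\ge\|\partial G\|+s\kappa^2,\qquad
 \|G\|^2\le s^2\kappa^2\le K\Delta\rho.
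\]
Lemma~\ref{l:dbar} gives a bounded solution of $\db U=G$ with $\|U\|\le7K$ on
$\T$. The function \eqref{e:solution} is then bounded and holomorphic, and
its boundary values have norm at most $\eta(1)+7K\le43N(\eta)$.
\end{proof}

\subsection{A row estimate}

It remains to deduce \eqref{e:least} from \eqref{e:rows}. As in
\cite[Lemma~4.5]{XYY}, we perturb a row on which $M$ is smallest. The
difference is that we estimate $M^\dagger H$ rather than $H$.

\begin{lem}\label{l:row}
Let $M\in\C^{r\times m}$ and $H\in\C^{r\times r}$ satisfy
$\|yH\|\le h(\|yM\|)$ for all unit rows $y$, and put $a=\sigma(M)$. If $a>0$,
then
\[
 \|M^\dagger H\|\le\sqrt2\,\frac{h(2a)}a.
\]
If $a=0$ and $h(t)=o(t)$ as $t\to0$, then $H=0$.
\end{lem}

\begin{proof}
Suppose that $a>0$, and choose a unit row $y_0$ with $\|y_0M\|=a$. Let $y$ be
any row with $\|yM\|=a$; then $\|y\|\le1$. After multiplying $y$ by a
unimodular constant, we may assume that $\re\langle y_0,y\rangle=0$. The rows
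$y_\pm=y_0\pm y$ satisfy $1\le\|y_\pm\|\le\sqrt2$ and $\|y_\pm M\|\le2a$.
Applying the hypothesis to $y_\pm/\|y_\pm\|$ gives
$\|y_\pm H\|\le\sqrt2\,h(2a)$. The same bound follows for
$y=(y_+-y_-)/2$. By homogeneity,
\[
 \|yH\|\le\sqrt2\,\frac{h(2a)}a\,\|yM\|\qquad\text{for every row }y.
\]
Take $y=xM^\dagger$, where $x$ is a unit row of length $m$. Since $M^\dagger M$
is an orthogonal projection, $\|yM\|\le1$, and the first assertion follows.

If $a=0$, the matrix $M_\varepsilon=[\,M\ \ \varepsilon I_r\,]$ also satisfies
the hypothesis, and $\sigma(M_\varepsilon)=\varepsilon$. Hence
\[
 \|H\|\le\|M_\varepsilon\|\,\|M_\varepsilon^\dagger H\|
 \le\sqrt2\,\|M_\varepsilon\|\frac{h(2\varepsilon)}\varepsilon
 \longrightarrow0\qquad(\varepsilon\to0).\qedhere
\]
\end{proof}

\subsection{Proof of the positive statements}

\begin{proof}[Proof of sufficiency in Theorem~\ref{t:matrix}]
Let $\cD_{r+1}(h)<\infty$, and let $M,H$ satisfy \eqref{e:rows}. Replacing
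$M$ by $M/L$ and $h(t)$ by $h(Lt)$, we may assume that $\|M\|_\infty\le1$. We
have $h(t)=O(t^{r+1})$ near zero. If $D\equiv0$, then $H=0$ by
Lemma~\ref{l:row}, and we take $X=0$.

Otherwise, put $\eta(t)=2^{r+2}\omega_{r+1}(2t^{1/r})$. This function is
nondecreasing, and a change of variables shows that $N(\eta)<\infty$. At
points where $D>0$, the number $a=\sigma(M)$ satisfies $0<a^r\le D$. By
Lemma~\ref{l:row},
\[
 \|M^\dagger H\|\le\sqrt2\,\frac{h(2a)}a
 \le2^{r+2}a^r\omega_{r+1}(2a)\le D\,\eta(D).
\]
Proposition~\ref{p:upper}, applied to each column of $H$, gives the solution.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem~\ref{t:main}]
For (i), form $M$ and $H$ as in \eqref{e:MH}. By Lemma~\ref{l:chi}(ii) and
the Cauchy--Schwarz inequality, \eqref{e:dom} gives
$\|yH\|\le h(\sqrt n\,\|yM\|)$ for every unit row $y$. Apply
Theorem~\ref{t:matrix} with $r=2$, $m=2n$ and the gauge $h(\sqrt n\,t)$, and
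then use Lemma~\ref{l:chi}(iii).

Part (iii) follows in the same way from the case $r=1$. For (ii), restrict
the data to the common slice, apply (iii) to the two splitting components of
$f$, and use Lemma~\ref{l:chi}(iv).
\end{proof}

\begin{proof}[Proof of the positive parts of Theorem~\ref{t:wolff}]
Form $M$ and $H$ as in \eqref{e:MH}. After multiplying all the data by a
positive constant, we may assume that $\|M\|_\infty\le1$. By
Lemma~\ref{l:chi}(ii), the bound $|f|\le S$ gives $HH^*\le nMM^*$. Hence
$|\det H|\le nD$, and $\|M^\dagger H\|\le\sqrt n$ wherever $D>0$. By
\eqref{e:det}, the product $f\ast f^c\ast f\ast f^c\ast f$ is represented by
$(\det H)^2H$. This matrix vanishes if $D\equiv0$. Otherwise,
\[
 \left\|M^\dagger(\det H)^2H\right\|\le n^{5/2}D^2\qquad\text{wherever }D>0.
\]
Proposition~\ref{p:upper} applies to its columns with $\eta(t)=n^{5/2}t$, and
Lemma~\ref{l:chi}(iii) gives (i).

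If $f$ is intrinsic, then $|f^{\ast4}|=|f|^4\le S^4$. So (ii) follows from
Theorem~\ref{t:main}(i), after adding a zero generator if $n=1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} M. Andersson, \emph{The corona theorem for matrices},
Math. Z. \textbf{201} (1989), 121--130.

\bibitem{BS} S. Bu and W. Schachermayer, \emph{Approximation of Jensen
measures by image measures under holomorphic functions and applications},
Trans. Amer. Math. Soc. \textbf{331} (1992), 585--608.

\bibitem{C} L. Carleson, \emph{Interpolations by bounded analytic functions
and the corona problem}, Ann. of Math. (2) \textbf{76} (1962), 547--559.

\bibitem{CPSW} F. Colombo, E. Pozzi, I. Sabadini and B. D. Wick,
\emph{The corona problem for slice hyperholomorphic functions},
Int. Math. Res. Not. IMRN (2026); arXiv:2501.00543.

\bibitem{CPSW2} F. Colombo, E. Pozzi, I. Sabadini and B. D. Wick,
\emph{The corona problem for slice holomorphic functions via the matrix
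corona problem}, arXiv:2608.12258.

\bibitem{DF} B. Drinovec Drnov\v sek and F. Forstneri\v c,
\emph{The Poletsky--Rosay theorem on singular complex spaces},
Indiana Univ. Math. J. \textbf{61} (2012); arXiv:1104.3968.

\bibitem{FW} F. Forstneri\v c and J. Winkelmann, \emph{Holomorphic discs with
dense images}, Math. Res. Lett. \textbf{12} (2005), 265--268.

\bibitem{Gai} D. Gaier, \emph{Lectures on Complex Approximation},
Birkh\"auser, Boston, 1987.

\bibitem{G} J. B. Garnett, \emph{Bounded Analytic Functions}, Graduate Texts
in Mathematics, vol.~236, Springer, New York, 2007.

\bibitem{GSS} G. Gentili, C. Stoppato and D. C. Struppa, \emph{Regular
Functions of a Quaternionic Variable}, Springer, Heidelberg, 2013.

\bibitem{HW} M. Hartz and B. D. Wick, \emph{Ideal membership in $H^\infty$:
Toeplitz corona approach}, arXiv:1709.07939.

\bibitem{HT} C. D. Holloway and T. T. Trent, \emph{Wolff's theorem on ideals
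for matrices}, arXiv:1304.2918.

\bibitem{LLZ} Z. Lin, Y. Lu and C. Zu, \emph{Corona theorem for the
quaternionic Hardy space}, arXiv:2608.08420.

\bibitem{Ner} A. A. Nersesyan, \emph{On Carleman sets}, Izv. Akad. Nauk
Armjan. SSR Ser. Mat. \textbf{6} (1971), 465--471.

\bibitem{Pol} E. A. Poletsky, \emph{Plurisubharmonic functions as solutions
of variational problems}, Proc. Sympos. Pure Math., vol.~52, Part~1,
Amer. Math. Soc., 1991, 163--171.

\bibitem{Tr02} S. Treil, \emph{Estimates in the corona theorem and ideals of
$H^\infty$: a problem of T.~Wolff}, J. Anal. Math. \textbf{87} (2002),
481--495.

\bibitem{Tr04} S. Treil, \emph{Lower bounds in the matrix corona theorem and
the codimension one conjecture}, Geom. Funct. Anal. \textbf{14} (2004),
1118--1133.

\bibitem{Tr07} S. Treil, \emph{The problem of ideals of $H^\infty$: beyond
the exponent $3/2$}, J. Funct. Anal. \textbf{253} (2007), 220--240.

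\bibitem{TW} S. Treil and B. D. Wick, \emph{The matrix-valued $H^p$ corona
problem in the disk and polydisk}, J. Funct. Anal. \textbf{226} (2005),
138--172.

\bibitem{U} A. Uchiyama, \emph{Corona theorems for countably many functions
and estimates for their solutions}, preprint, UCLA, 1980.

\bibitem{XYY} Z. Xu, W. Yang and C. Yuan, \emph{Wolff-type ideal theorems for
slice regular functions}, arXiv:2611.25817.

\end{thebibliography}

\end{document}
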